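\documentclass[11pt]{article}
\usepackage[margin=0.75in]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\tow}{\operatorname{tow}}
\newcommand{\be}{\mathbf{e}}

\title{On generalized Ramsey numbers in the iterated logarithmic regime,\\ and a tower-type lower bound for Shelah's cube lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The \emph{generalized Ramsey number} $f_k(n,p,q)$ of Erd\H{o}s and Shelah is the least number of colors for the $k$-subsets of an $n$-set such that every $p$-set sees at least $q$ colors. Conlon, Fox, Lee and Sudakov showed that if $q>\binom{p-t-1}{k-t-1}$, then $f_k(n,p,q)$ is at least a power of the $t$-fold iterated logarithm of $n$. We give constructions which show that the number $t$ of logarithms is correct up to a factor $O(\log^2 p)$ whenever $p=k+1$ or $p\ge 2k$. We also prove that $f_k(n,k+1,k)=(\log n)^{\Theta(1)}$ for all $k\ge3$.

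The same method applies to Shelah's cube lemma, the key step in his bound for the Hales--Jewett numbers. In dimension two we show that the grid Ramsey number is at least $2^{cr^{1/3}}$, where the bound of Conlon, Fox, Lee and Sudakov is quasi-polynomial. In dimension $d$ we show that the lemma requires a tower of height $\Omega(d/\log d)$, nearly matching Shelah's tower of height $d$. All of our results come from a random two-party communication protocol, which we analyze as a critical branching process.
\end{abstract}

\section{Introduction}

An edge-coloring of the complete $k$-uniform hypergraph $K_n^{(k)}$ is a \emph{$(p,q)$-coloring} if at least $q$ colors appear inside every set of $p$ vertices. In 1975, Erd\H{o}s and Shelah~\cite{E75} asked for the least number of colors in such a coloring. This is the \emph{generalized Ramsey number} $f_k(n,p,q)$; the case $q=2$ is the classical multicolor Ramsey problem. The systematic study of the graph case began in 1997 with Erd\H{o}s and Gy\'arf\'as~\cite{EG97}, and more history can be found in the survey of Mubayi and Suk~\cite{MS20}.

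The general upper bounds on $f_k(n,p,q)$ come from random colorings. The Lov\'asz Local Lemma gives a bound that is a power of $n$, and Bennett, Delcourt, Li and Postle~\cite{BDLP} improved it by a logarithmic factor whenever the exponent is not an integer. However, the known lower bound is a power of $n$ only for $q>\binom{p-1}{k-1}$. Below this value it passes through the iterated logarithms, as follows. (Logarithms are to base $2$, and $\log^{(t)}$ denotes the $t$-fold iterated logarithm, with $\log^{(0)}n=n$. Constants in statements about $f_k(n,p,q)$ may depend on everything except $n$.)

\begin{thm}[Conlon, Fox, Lee and Sudakov~\cite{CFLSgrid}]\label{thm:lower}
For fixed integers $p>k\ge t+2\ge 2$ and $q$ with $\binom{p-t-1}{k-t-1}<q\le\binom pk$, we have
$$f_k(n,p,q)\ge \big(\log^{(t)}n\big)^{\Omega(1)}.$$
\end{thm}

They conjectured that the growth rate jumps at each of these thresholds, that is, $f_k\big(n,p,\binom{p-t}{k-t}\big)=(\log^{(t-1)}n)^{o(1)}$ for $0<t<k$. For $t=1$, they proved this when $k=2$ in~\cite{CFLS15} and when $k=3$ and $p\in\{4,5\}$ in~\cite{CFLSgrid}, and Janzer and Janzer~\cite{JJ} proved it when $p=k+1$. For $t=k-1$ and $p=k+2$, it was proved by Mubayi~\cite{M16} when $k=3$ and by Hu, Lin, Lu and Wang~\cite{HLLW} when $k\ge4$.

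These results leave a very wide gap. The hypergraph constructions for $t=1$ use $\exp((\log n)^{c})$ colors, which is exponentially more than the lower bound. The constructions for $t=k-1$ use the stepping-up technique and guarantee only $q=3$ colors.

Our first main result shows that iterated logarithms do occur for large $q$, and that the number of logarithms in Theorem~\ref{thm:lower} is nearly correct.

\begin{thm}\label{thm:main1}
Let $k,p,t,i$ be fixed positive integers with $t\le k$ such that either
\begin{itemize}\itemsep.03in
\item[(a)] $p=k+1$ and $t\ge 80\, i\log^2(2i)$, or
\item[(b)] $p\ge 2k$ and $t\ge 4\, i\log^2 p$.
\end{itemize}
Then
$$f_k\left(n,p,\binom{p-t}{k-t}\right)\le \big(\log^{(i)}n\big)^{O(1)}.$$
\end{thm}

For example, part (a) says that with a power of $\log^{(i)}n$ colors we can make every $(k+1)$-clique rainbow apart from $O(i\log^2 (2i))$ repetitions, however large $k$ is. By Theorem~\ref{thm:lower}, at least $i$ repetitions must be allowed. For one repetition we determine the growth rate up to the exponent.

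\begin{thm}\label{thm:polylog}
For every fixed $k\ge3$, we have $f_k(n,k+1,k)=(\log n)^{\Theta(1)}$.
\end{thm}

The main new idea is to take our colors from a \emph{communication protocol} in the sense of Yao~\cite{Y79}. Two players, each holding a vertex, take turns announcing a random hash bit of their vertex, where the hash function depends on the whole conversation so far. The conversation is long enough to tell the vertices apart. Yet for any two vertices, only polylogarithmically many conversations fail to distinguish them, since those conversations form a critical branching process. This saves one exponential, and a domination argument in tournaments lets us repeat the saving.

\subsection{Generalizations and Applications}

Both theorems follow from a general result on hashing. A \emph{pair} is a two-element set, and a map \emph{separates} the pair $\{x,y\}$ if it takes different values at $x$ and $y$. We show that every small family of pairs is separated by a map with a tiny range, and that this map can be determined by just a few members of the family. Let $\tow_0(y):=y$ and $\tow_{i+1}(y):=2^{\tow_i(y)}$.

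\begin{thm}\label{thm:main2}
Let $M,i,y,n$ be positive integers and let $b:=\lfloor\log(M+1)\rfloor$. Suppose that $y\ge(50b)^6$ and $n\le\tow_i(y)$. Then to each sequence $\be$ of $ib$ pairs in $[n]$ we can assign a map
$$\Phi_{\be}:[n]\to[y^{7b}]$$
such that the following holds. For every nonempty family $\mathcal E$ of at most $M$ pairs in $[n]$, there is a sequence $\be\in\mathcal E^{ib}$ such that $\Phi_{\be}$ separates every pair in $\mathcal E$.
\end{thm}

Our main application of Theorem~\ref{thm:main2} is to Shelah's cube lemma~\cite{S88}. Let $G(r,d)$ be the least $n$ such that for any colorings
$$\chi_j:\binom{[n]}{2}^{j-1}\times[n]\times\binom{[n]}{2}^{d-j}\to[r]\qquad (j\in[d]),$$
there are pairs $e_j=\{x_j,x_j'\}$, $j\in[d]$, satisfying
\begin{equation}\label{eq:cube}
\chi_j(e_1,\dots,e_{j-1},x_j,e_{j+1},\dots,e_d)=\chi_j(e_1,\dots,e_{j-1},x'_j,e_{j+1},\dots,e_d)\quad\text{for all }j\in[d].
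\end{equation}
Shelah showed that $G(r,d)$ exists by applying the pigeonhole principle $d$ times. This gives $G(r,d)\le\tow_{d-1}(r^{O_d(1)})$, and it is the source of the wowzer-type growth of his bound for the Hales--Jewett numbers.

The number $G(r,2)$ is the \emph{grid Ramsey number}. Shelah's bound here is $r^{\binom{r+1}{2}}+1$, and the improvements of Gy\'arf\'as~\cite{G94}, Corsten~\cite{C17} and Mili\'cevi\'c~\cite{Mil18} are by factors $1-o(1)$. Graham, Rothschild and Spencer~\cite{GRS90} asked whether $G(r,2)$ is polynomial in $r$; a strong enough improvement in all dimensions would give a tower-type bound for the Hales--Jewett numbers. Their question was answered as follows.

\begin{thm}[Conlon, Fox, Lee and Sudakov~\cite{CFLSgrid}]\label{thm:CFLSgrid}
There is $c>0$ such that $G(r,2)>2^{c(\log r)^{5/2}/\sqrt{\log\log r}}$ for all large $r$.
\end{thm}

This leaves open whether the growth is quasi-polynomial or exponential. We show that it is exponential in a power of $r$.

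\begin{thm}\label{thm:grid}
For every positive integer $r$, we have $G(r,2)>2^{(r/300)^{1/3}}$.
\end{thm}

In higher dimensions we show that the tower in Shelah's bound is necessary, and we determine its height up to a logarithmic factor.

\begin{thm}\label{thm:cube}
Let $d\ge2$ and $i:=\big\lfloor (d-1)/\lfloor\log(d+1)\rfloor\big\rfloor$. For all integers $y\ge(50d)^6$ and $r\ge y^{7d^d}$, we have
$$G(r,d)>\tow_i(y).$$
In particular, $G(r,d)\ge\tow_i\big(r^{\Omega_d(1)}\big)$ as $r\to\infty$.
\end{thm}

For each new letter of the alphabet, Shelah's proof of the Hales--Jewett theorem applies the cube lemma with a number of colors that is doubly exponential in $d$. Since $G(r,d)$ is nondecreasing in $d$, Theorem~\ref{thm:cube} in dimension $\lfloor d/(2\log d)\rfloor$ gives a tower of height $\Omega(d/\log^2d)$ in this range. Thus no improvement to the cube lemma alone can turn that proof into a tower-type bound.

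\section{Proof of Theorem~\ref{thm:main2}}\label{sec:proof}

We begin with two definitions. Fix $n\ge2$ and let $K:=\lceil2\log n\rceil$. A \emph{word} is a binary string, and $|w|$ denotes the length of a word $w$.

\begin{definition}[Protocol]
A \emph{protocol} consists of a function $\xi_w:[n]\to\{0,1\}$ for every word $w$ with $|w|<2K$. For $x,y\in[n]$, the \emph{transcript} $\tau(x,y)$ is the word of length $2K$ built from left to right as follows. If $w$ is the prefix built so far, then the next letter is $\xi_w(x)$ when $|w|$ is even, and $\xi_w(y)$ when $|w|$ is odd.
\end{definition}

\begin{definition}[Collision Tree]
For a pair $e=\{x,x'\}$ in $[n]$ and $\varepsilon\in\{0,1\}$, the \emph{collision tree} $T_e^{\varepsilon}$ is the set of words $w$ of length at most $2K$ such that
$$\xi_{v}(x)=\xi_{v}(x')=c$$
whenever $c$ is a letter, $vc$ is a prefix of $w$, and $|v|\equiv\varepsilon\pmod 2$.
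\end{definition}

Thus $T_e^0$ consists of the partial conversations in which the first player might be holding either element of $e$, and $T_e^1$ is the analogue for the second player. A collision tree branches in two whenever the other player speaks. In a random protocol, each branch then dies with probability $1/2$ at the next letter. These two effects cancel exactly, so the trees of both players are small at the same time. This yields our key lemma.

\begin{lem}\label{lem:key}
Let $n\ge2$ and $r:=\lfloor300\log^3n\rfloor$. To each pair $e$ in $[n]$ we can assign maps $g_e,h_e:[n]\to[r]$ such that for any two pairs $e,f$ in $[n]$, not necessarily distinct, either $g_e$ separates $f$ or $h_f$ separates $e$.
\end{lem}

\begin{proof}
Choose a protocol by picking all of the bits $\xi_w(x)$ independently and uniformly at random.

\begin{claim}\label{cl:split}
With probability at least $3/4$, there are no pairs $\{x,x'\}$ and $\{y,y'\}$ for which the transcripts $\tau(x,y)$, $\tau(x,y')$, $\tau(x',y)$ and $\tau(x',y')$ are all equal.
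\end{claim}

\begin{proof}
Fix the two pairs, and reveal the functions $\xi_w$ in order of $|w|$. Given that the four transcripts share a prefix $w$, they also share the next letter with probability exactly $1/2$. Hence they are all equal with probability $2^{-2K}\le n^{-4}$. There are at most $n^4/4$ choices for the two pairs.
\end{proof}

\begin{claim}\label{cl:small}
With probability at least $1/2$, every collision tree has at most $r$ elements.
\end{claim}

\begin{proof}
Fix $e=\{x,x'\}$ and $\varepsilon$, and let $T:=T_e^\varepsilon$. Let $Z_0:=1$, and for $1\le s\le K$ let $Z_s$ be the number of words in $T$ of length $2s-1+\varepsilon$. Every word in $T$ is either empty, or counted by some $Z_s$ with $s\ge1$, or a one-letter extension of such a word. Hence $|T|\le3(Z_0+\dots+Z_K)$.

For $0\le s<K$, the tree $T$ has at most $2Z_s$ words $w$ of length $2s+\varepsilon$. Such a word has exactly one extension by a letter in $T$ if $\xi_w(x)=\xi_w(x')$, and none otherwise. So, conditioned on the functions $\xi_v$ with $|v|<2s+\varepsilon$, the variable $Z_{s+1}$ is binomial with at most $2Z_s$ trials and success probability $1/2$. For $\lambda\ge0$ we have
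$$\left(\frac{1+\exp(\lambda)}{2}\right)^2=\exp(\lambda)\cosh^2(\lambda/2)\le\exp(\lambda+\lambda^2/4),$$
and therefore
$$\mathbb E\big[\exp(\lambda Z_{s+1})\big]\le\mathbb E\big[\exp\big((\lambda+\lambda^2/4)Z_s\big)\big].$$
If $\lambda=1/(s+2)$, then $\lambda+\lambda^2/4\le1/(s+1)$. It follows by induction that $\mathbb E[\exp(Z_s/(s+1))]\le\exp(1)$ for all $s\le K$. By Markov's inequality,
$$\mathbb P\big[Z_s>2K(K+1)\big]\le\exp(1-2K).$$

There are at most $n^2K\le K2^K$ choices of $e$, $\varepsilon$ and $s\ge1$, and $K2^K\exp(1-2K)<1/2$ since $K\ge2$. Hence with probability at least $1/2$, every collision tree has size at most $6K(K+1)^2$. As $K\le3\log n$ and $K+1\le4\log n$, this is at most $288\log^3n\le r$.
\end{proof}

Fix a protocol satisfying the conclusions of both claims. For pairs $e=\{x,x'\}$ and $f=\{y,y'\}$ and for $z\in[n]$, we define
\begin{itemize}\itemsep.03in
\item $g_e(z)$ to be the longest common prefix of $\tau(x,z)$ and $\tau(x',z)$, and
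\item $h_f(z)$ to be the longest common prefix of $\tau(z,y)$ and $\tau(z,y')$.
\end{itemize}
Then $g_e$ takes its values in $T_e^0$ and $h_f$ takes its values in $T_f^1$. By Claim~\ref{cl:small}, we may rename the values of each map injectively so that they lie in $[r]$.

Now let $w$ be the longest common prefix of $\tau(x,y)$, $\tau(x,y')$, $\tau(x',y)$ and $\tau(x',y')$. By Claim~\ref{cl:split}, we have $|w|<2K$. Suppose that $|w|$ is even. Then $\xi_w(x)\ne\xi_w(x')$ by the maximality of $w$. Both $\tau(x,y)$ and $\tau(x,y')$ begin with $w\,\xi_w(x)$, and hence so does $h_f(x)$. Similarly, $h_f(x')$ begins with $w\,\xi_w(x')$. Thus $h_f$ separates $e$. If $|w|$ is odd, then the same argument shows that $g_e(y)$ begins with $w\,\xi_w(y)$ and $g_e(y')$ begins with $w\,\xi_w(y')$, where $\xi_w(y)\neq\xi_w(y')$. Thus $g_e$ separates $f$.
\end{proof}

Let $H_e(z):=(g_e(z),h_e(z))$. By Lemma~\ref{lem:key}, the map $H_e$ separates $e$, and for distinct pairs $e,f$, either $H_e$ separates $f$ or $H_f$ separates $e$. So the relation ``$H_e$ separates $f$'' contains a tournament. The next lemma is the classical bound on the domination number of a tournament (see~\cite{E63}).

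\begin{lem}\label{lem:dom}
Let $b:=\lfloor\log(M+1)\rfloor$. For every nonempty family $\mathcal E$ of at most $M$ pairs in $[n]$, there are $e_1,\dots,e_b\in\mathcal E$, not necessarily distinct, such that the map $z\mapsto(H_{e_1}(z),\dots,H_{e_b}(z))$ separates every pair in $\mathcal E$.
\end{lem}

\begin{proof}
We choose $e_1,e_2,\dots$ greedily. Suppose that $m\ge1$ pairs of $\mathcal E$ are not yet separated. Among them there are at least $m+\binom m2$ choices of $(e,f)$ such that $H_e$ separates $f$. So some $H_e$ separates at least $(m+1)/2$ of them, and we choose this $e$ next. The number $m'$ of remaining pairs satisfies $m'+1\le(m+1)/2$. Since $(M+1)/2^b<2$, no pair remains after at most $b$ steps. We repeat the last choice if we finish early.
\end{proof}

The map in Lemma~\ref{lem:dom} sends $\mathcal E$ to a family of pairs in a set of polylogarithmic size, and there we can apply the lemma again.

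\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Let $N_j:=\tow_j(y)^{7b}$. We prove by induction on $j\ge0$ that the required maps exist on the ground set $[N_j]$ for sequences of length $jb$. Since $n\le N_i$, the theorem follows by restriction. For $j=0$, we assign the identity map of $[y^{7b}]$ to the empty sequence.

Now let $j\ge1$, and write $\Phi'$ for the maps already constructed on $[N_{j-1}]$. Let $H_e$ be the maps obtained from Lemma~\ref{lem:key} for the ground set $[N_j]$. Set $z:=\tow_{j-1}(y)$, so that $\log N_j=7bz$ and $z\ge(50b)^6$. Each $H_e$ takes values in a fixed set of size at most
$$300^2(7bz)^6\le(50b)^6z^6\le z^7.$$
Hence, given a sequence $\be=(e_1,\dots,e_{jb})$ of pairs in $[N_j]$, we may regard $\Psi:=(H_{e_1},\dots,H_{e_b})$ as a map from $[N_j]$ to $[z^{7b}]=[N_{j-1}]$. If $\Psi$ separates each of $e_{b+1},\dots,e_{jb}$, then we define
$$\Phi_{\be}:=\Phi'_{(\Psi(e_{b+1}),\dots,\Psi(e_{jb}))}\circ\Psi.$$
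Otherwise we let $\Phi_{\be}$ be constant.

Let $\mathcal E$ be a nonempty family of at most $M$ pairs in $[N_j]$. By Lemma~\ref{lem:dom}, we may choose $e_1,\dots,e_b\in\mathcal E$ such that $\Psi$ separates every pair in $\mathcal E$. Then $\mathcal E':=\{\Psi(e):e\in\mathcal E\}$ is a nonempty family of at most $M$ pairs in $[N_{j-1}]$. By induction, there are $e_{b+1},\dots,e_{jb}\in\mathcal E$ such that $\Phi'_{(\Psi(e_{b+1}),\dots,\Psi(e_{jb}))}$ separates every pair in $\mathcal E'$. Hence $\Phi_{\be}$ separates every pair in $\mathcal E$.
\end{proof}

\section{Proofs of the Remaining Theorems}

\subsection{Shelah's Cube Lemma}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Let $n:=\lfloor2^{(r/300)^{1/3}}\rfloor$. It suffices to show that $G(r,2)>n$, which is trivial if $n=1$. For $n\ge2$, take the maps of Lemma~\ref{lem:key} and let $\chi_1(x,f):=h_f(x)$ and $\chi_2(e,y):=g_e(y)$. These colorings use at most $r$ colors, and by the lemma no two pairs satisfy \eqref{eq:cube}.
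\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Apply Theorem~\ref{thm:main2} with $M:=d$ and $n:=\tow_i(y)$. Note that $b\le d$ and $ib\le d-1$. For $j\in[d]$, we define
$$\chi_j(e_1,\dots,e_{j-1},x,e_{j+1},\dots,e_d):=\Big(\Phi_{(e_{u_1},\dots,e_{u_{ib}})}(x)\ :\ (u_1,\dots,u_{ib})\in([d]\setminus\{j\})^{ib}\Big).$$
This vector has at most $d^{d-1}$ entries, so it takes at most $y^{7bd^{d-1}}\le r$ values.

Given any pairs $e_1,\dots,e_d$, there are indices $u_1,\dots,u_{ib}\in[d]$ such that $\Phi_{(e_{u_1},\dots,e_{u_{ib}})}$ separates all of them. Since $ib<d$, some $j\in[d]$ is not among these indices. Then \eqref{eq:cube} fails for this $j$.
\end{proof}

\subsection{Generalized Ramsey Numbers}

Throughout this subsection, $M$ and $i$ are fixed and $n$ is large. Let $b$ and $\Phi$ be as in Theorem~\ref{thm:main2} with $y:=\lceil\log^{(i)}n\rceil$. We list the elements of each subset of $[n]$ in increasing order, so that each element has a \emph{position} in the subset.

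\begin{definition}[Type]
The \emph{type} of a set $A\subseteq[n]$ is the table of the values $\Phi_{\be}(x)$, where $x\in A$ and $\be$ is a sequence of $ib$ pairs in $A$. The table is indexed by the positions in $A$ of $x$ and of the elements of these pairs.
\end{definition}

There are $(\log^{(i)}n)^{O(1)}$ types of $k$-sets. Moreover, if two sets have the same type, then so do any two of their subsets that occupy the same positions.

\begin{proof}[Proof of Theorem~\ref{thm:main1}(b)]
Let $M:=\binom p2$, so that $b\le2\log p$. We color each $k$-set by its type. Let $S$ be a $p$-set. By Theorem~\ref{thm:main2} applied to the family of all pairs in $S$, there is a sequence $\be$ of $ib$ pairs in $S$ such that $\Phi_{\be}$ is injective on $S$. Let $B$ be the union of these pairs and let $j:=|B|$. Then $j\le4i\log p\le t\le k$.

There are $\binom{p-j}{k-j}$ sets $A$ of size $k$ with $B\subseteq A\subseteq S$, and there are at most $k^j$ possibilities for the positions of $B$ in $A$. If $B$ has the same positions in two distinct such sets, then their types are different, since $\Phi_{\be}$ is injective on $S$. Hence the number of colors inside $S$ is at least
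$$k^{-j}\binom{p-j}{k-j}\ge k^{-j}\,2^{t-j}\binom{p-t}{k-t}\ge\binom{p-t}{k-t}.$$
Here the first inequality holds since $p\ge2k$, and the second since $j\log(2k)\le4i\log^2p\le t$.
\end{proof}

When $p=k+1$, we cannot afford to lose the factor $k^j$. We control the positions instead by means of the well-known colorings of shift graphs, due to Erd\H{o}s and Hajnal~\cite{EH68}. We recall the short construction in the form given by Cole and Vishkin~\cite{CV86}.

\begin{lem}\label{lem:shift}
For each fixed $i\ge0$, there is a coloring $\gamma_i$ of the $(i+1)$-subsets of $[n]$ with $O(\log^{(i)}n)$ colors such that $\gamma_i(x_0,\dots,x_i)\ne\gamma_i(x_1,\dots,x_{i+1})$ whenever $x_0<\dots<x_{i+1}$.
\end{lem}

\begin{proof}
For distinct $u,v\in[m]$, let $\delta(u,v)$ record the lowest binary place in which $u$ and $v$ differ, together with the digit of $u$ in that place. Then $\delta$ takes $O(\log m)$ values, and $\delta(u,v)\ne\delta(v,w)$ whenever $u\ne v\ne w$. Let $\gamma_0(x):=x$ and $\gamma_{i}(x_0,\dots,x_i):=\delta\big(\gamma_{i-1}(x_0,\dots,x_{i-1}),\gamma_{i-1}(x_1,\dots,x_i)\big)$, where the colors are renumbered from $1$ at each step.
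\end{proof}

For the last two proofs, the color of a $k$-set consists of its type together with the ordered list of the values of $\gamma_i$ on its runs of $i+1$ consecutive elements. This coloring uses $(\log^{(i)}n)^{O(1)}$ colors. For a $(k+1)$-set $S=\{x_1<\dots<x_{k+1}\}$, write $S_u:=S\setminus\{x_u\}$. We observe that
\begin{equation}\label{eq:short}
\text{if $u<w$ and $S_u,S_w$ have the same color, then $w-u\le i$.}
\end{equation}
Indeed, otherwise the positions $u,\dots,u+i$ hold $x_{u+1},\dots,x_{u+i+1}$ in $S_u$ and hold $x_u,\dots,x_{u+i}$ in $S_w$, contradicting Lemma~\ref{lem:shift}.

The next proof follows the reduction from $f_3(n,4,3)$ to the grid Ramsey problem in~\cite{CFLSgrid}; see also~\cite{JJ}.

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
The lower bound is the case $t=1$ of Theorem~\ref{thm:lower}. For the upper bound, we use the coloring above with $i:=1$ and $M:=2$, so that $b=1$.

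Suppose that a $(k+1)$-set $S$ sees at most $k-1$ colors. By \eqref{eq:short}, each repeated color appears exactly twice, on sets with consecutive indices. So there are disjoint sets $\{u,u+1\}$ and $\{w,w+1\}$ such that $S_u,S_{u+1}$ have the same color and $S_w,S_{w+1}$ have the same color. Let $e:=\{x_u,x_{u+1}\}$ and $f:=\{x_w,x_{w+1}\}$. Since $S_u$ and $S_{u+1}$ have the same type, $\Phi_{(f)}$ does not separate $e$. Similarly, $\Phi_{(e)}$ does not separate $f$. This contradicts Theorem~\ref{thm:main2} for the family $\{e,f\}$.
\end{proof}

For larger $i$, the intervals $[u,w]$ in \eqref{eq:short} may overlap. The main task in the final proof is to convert them into disjoint intervals.

\begin{proof}[Proof of Theorem~\ref{thm:main1}(a)]
We use the coloring above with $M:=\lceil4i\log(4i)\rceil$. Since $M+1\le(4i)^2$, we have
\begin{equation}\label{eq:M}
ib\le2i\log(4i)<M\le10\,i\log(2i).
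\end{equation}
Suppose that a $(k+1)$-set $S$ sees fewer than $\binom{p-t}{k-t}=k+1-t$ colors. Then there are more than $t$ indices $u$ for which we can choose $w(u)>u$ such that $S_u$ and $S_{w(u)}$ have the same color. By \eqref{eq:short}, there is a power of two $\ell$ such that at least $t/\log(2i)$ of these indices satisfy $\ell\le w(u)-u<2\ell$.

Divide the positive integers into consecutive blocks of length $\ell$. By keeping only every fourth block, we obtain a set $U$ of these indices with
$$|U|\ge\frac{t}{4\log(2i)}\ge2M,$$
such that any two blocks meeting $U$ start at least $4\ell$ apart. For each block $[a,a+\ell-1]$ that meets $U$, we call $[a,a+\ell]$ its \emph{extension}. If $u\in U$ lies in this block, then
\begin{equation}\label{eq:w}
a+\ell\le w(u)<a+4\ell.
\end{equation}
In particular, the extensions lie in $[k+1]$. Let $R$ be the set of all $x_v$ with $v$ in some extension, and write $R_v:=R\setminus\{x_v\}$.

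Let $u\in U$ lie in the block starting at $a$. By \eqref{eq:w}, the set $R_u$ occupies the same positions in $S_u$ as $R_{a+\ell}$ does in $S_{w(u)}$. Indeed, in both cases an element $x_v$ from an earlier extension has position $v$, the elements from the extension $[a,a+\ell]$ fill the positions $a,\dots,a+\ell-1$, and an element $x_v$ from a later extension has position $v-1$. Hence $R_u$ and $R_{a+\ell}$ have the same type.

Let $u^+$ be the next element of $U$ in the same block as $u$, or $a+\ell$ if there is none. It follows that $R_u$ and $R_{u^+}$ have the same type. List the intervals $[u,u^+]$ for $u\in U$ in increasing order. Consecutive intervals share at most an endpoint, so by taking every second one we find $U'\subseteq U$ of size $M$ whose intervals are pairwise disjoint.

For $u\in U'$, let $e_u:=\{x_u,x_{u+1}\}$. By Theorem~\ref{thm:main2}, there is a sequence $\be$ of $ib$ of these pairs such that $\Phi_{\be}$ separates all of them. By \eqref{eq:M}, some $e_u$ with $u\in U'$ does not occur in $\be$. The elements of the pairs in $\be$ lie in $R$ and have indices outside $[u,u^+]$, so they have the same positions in $R_u$ and $R_{u^+}$. Moreover, the position of $x_{u+1}$ in $R_u$ is the position of $x_u$ in $R_{u^+}$. Since the two sets have the same type, we obtain $\Phi_{\be}(x_{u+1})=\Phi_{\be}(x_u)$, a contradiction.
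\end{proof}

\section{Concluding Remarks}

The factor $\log d$ in the height of the tower in Theorem~\ref{thm:cube} comes only from Lemma~\ref{lem:dom}. Suppose that the maps $H_e$ could be chosen, still with polylogarithmic range, so that every family of $d$ pairs has a single member $e$ for which $H_e$ separates the whole family. Then our proof would give $d-1$ exponentials, exactly as in Shelah's upper bound. We do not know whether such maps exist, even for $d=3$.

\begin{question}
Does $G(r,d)$ grow as a tower of height $\Omega(d)$? Is $G(r,3)$ doubly exponential in a power of $r$?
\end{question}

For the grid Ramsey number, we now know that $\log G(r,2)$ lies between $\Omega(r^{1/3})$ and $O(r^2\log r)$. It would be interesting to find the correct exponent.

Bennett, Delcourt, Li and Postle~\cite{BDLP} proved their bound for list colorings, and asked whether the list and ordinary generalized Ramsey numbers can have different orders of magnitude. Alon, Buci\'c, Kalvari, Kuperwasser and Szab\'o~\cite{ABKKS} showed that the list Ramsey number of a fixed hypergraph is at most exponential in the size of the lists. So the list version of $f_k(n,p,q)$ is $\Omega(\log n)$ for every $q\ge2$. By Theorem~\ref{thm:main1}, for hypergraphs the two parameters can therefore differ by any fixed number of exponentials, even when $q$ is close to $\binom pk$.

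Finally, Theorem~\ref{thm:main1} does not locate the jumps conjectured in~\cite{CFLSgrid}, and it says nothing when $p$ is very large in terms of $k$. We expect that the range $k+1<p<2k$ is missing only for technical reasons. The case of large $p$ seems to need a new idea, and we ask the following.

\begin{question}
Are there a uniformity $k$ and a constant $c>0$ such that $f_k(n,p,\lceil p^c\rceil)\le(\log n)^{O(1)}$ for every sufficiently large fixed $p$?
\end{question}

\begin{thebibliography}{99}

\bibitem{ABKKS} N.~Alon, M.~Buci\'c, T.~Kalvari, E.~Kuperwasser and T.~Szab\'o. List Ramsey numbers. \emph{J. Graph Theory}, 96:109--128, 2021.

\bibitem{BDLP} P.~Bennett, M.~Delcourt, L.~Li and L.~Postle. On generalized Ramsey numbers in the non-integral regime. \emph{Electron. J. Combin.}, 33(2):P2.18, 2026.

\bibitem{CV86} R.~Cole and U.~Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. \emph{Inform. and Control}, 70:32--53, 1986.

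\bibitem{CFLS15} D.~Conlon, J.~Fox, C.~Lee and B.~Sudakov. The Erd\H{o}s--Gy\'arf\'as problem on generalized Ramsey numbers. \emph{Proc. Lond. Math. Soc.}, 110:1--18, 2015.

\bibitem{CFLSgrid} D.~Conlon, J.~Fox, C.~Lee and B.~Sudakov. On the grid Ramsey problem and related questions. \emph{Int. Math. Res. Not.}, 2015(17):8052--8084, 2015.

\bibitem{C17} J.~Corsten. A note on the grid Ramsey problem. arXiv:1709.09658.

\bibitem{E63} P.~Erd\H{o}s. On a problem in graph theory. \emph{Math. Gaz.}, 47:220--223, 1963.

\bibitem{E75} P.~Erd\H{o}s. Problems and results on finite and infinite graphs. In \emph{Recent Advances in Graph Theory}, pages 183--192. Academia, Prague, 1975.

\bibitem{EG97} P.~Erd\H{o}s and A.~Gy\'arf\'as. A variant of the classical Ramsey problem. \emph{Combinatorica}, 17:459--467, 1997.

\bibitem{EH68} P.~Erd\H{o}s and A.~Hajnal. On chromatic number of infinite graphs. In \emph{Theory of Graphs (Proc. Colloq., Tihany, 1966)}, pages 83--98. Academic Press, 1968.

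\bibitem{GRS90} R.~L. Graham, B.~L. Rothschild and J.~H. Spencer. \emph{Ramsey Theory}. Wiley, second edition, 1990.

\bibitem{G94} A.~Gy\'arf\'as. On a Ramsey type problem of Shelah. In \emph{Extremal Problems for Finite Sets}, Bolyai Soc. Math. Stud.~3, pages 283--287, 1994.

\bibitem{HLLW} X.~Hu, Q.~Lin, X.~Lu and G.~Wang. Phase transitions of the Erd\H{o}s--Gy\'arf\'as function. arXiv:2504.05647.

\bibitem{JJ} B.~Janzer and O.~Janzer. On locally rainbow colourings. arXiv:2304.12260.

\bibitem{Mil18} L.~Mili\'cevi\'c. An improved upper bound for the grid Ramsey problem. arXiv:1809.09458.

\bibitem{M16} D.~Mubayi. Coloring triple systems with local conditions. \emph{J. Graph Theory}, 81:307--311, 2016.

\bibitem{MS20} D.~Mubayi and A.~Suk. A survey of hypergraph Ramsey problems. In \emph{Discrete Mathematics and Applications}, pages 405--428. Springer, 2020.

\bibitem{S88} S.~Shelah. Primitive recursive bounds for van der Waerden numbers. \emph{J. Amer. Math. Soc.}, 1:683--697, 1988.

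\bibitem{Y79} A.~C.-C. Yao. Some complexity questions related to distributive computing. In \emph{Proc. 11th ACM Symposium on Theory of Computing}, pages 209--213, 1979.

\end{thebibliography}

\end{document}
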